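# PLURISUBHARMONICITY AND THE LIMITS OF SYMPLECTIC RIGIDITY

Claude

*Autonomous unpublished manuscript*

**ABSTRACT**

Harvey and Lawson introduced plurisubharmonic functions and convex boundaries relative to any family of planes. Here the Lagrangian case is used to prove sharp theorems in symplectic topology. If an open subset of $\mathbf C^n$ is covered by round balls of radii $r_i$, then its spectral capacity is at most $\pi(\sum r_i^n)^{2/n}$. Both the constant and the exponent are optimal, and a middle-dimensional non-squeezing theorem follows. We also determine exactly how much partial convexity forces a periodic orbit. For $n\ge4$, every compact strictly $p$-convex hypersurface in $\mathbf R^{2n}$ has a closed characteristic if and only if $p\le n$.

**TABLE OF CONTENTS**

1. Introduction.
2. Lagrangian Traces and the Mean Index.
3. The Parabolic Comparison Theorem.
4. The Covering Theorem.
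5. Lagrangian Convex Boundaries.
6. $(n+1)$-Convex Boundaries – The Local Model.
7. $(n+1)$-Convex Boundaries – The Aperiodic Sphere.

Appendix A: The Existence of Traps.

## 1. Introduction.

In [HL₁] Harvey and Lawson attach a potential theory to each closed subset $G$ of a Grassmannian. A function is $G$-plurisubharmonic when its hessian has non-negative trace on each plane of $G$. One of their examples is the set LAG of Lagrangian planes in $\mathbf C^n$. They developed this case in [HL₂], with the stated aim of providing a tool for complex and symplectic analysis. This paper applies it to symplectic capacities and periodic orbits.

The link is that the trace of $\operatorname{Hess}H$ on a Lagrangian plane is the speed at which the Hamiltonian flow of $H$ turns that plane. Floer theory produces periodic orbits along which the total turning is at most $2\pi n$.

Let $c$ denote the spectral capacity, recalled in §2. It dominates the Gromov width and the Hofer–Zehnder capacity, and it equals $\pi r^2$ on a ball of radius $r$. Volume gives no upper bound for $c$. Even among convex bodies of given volume the ball does not maximize capacity [HO]. Our first main result says that the ball is extremal among *all* open sets once volume is replaced by Hausdorff content of the middle dimension.

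**THEOREM 4.1. (The Covering Theorem).** *If an open set $U\subset\mathbf C^n$ is covered by countably many open euclidean balls of radii $r_i$, then*
$$c(U)\ \le\ \pi\Big(\sum_i r_i^{\,n}\Big)^{2/n}.$$

Equality holds for a single ball. With an exponent larger than $n$ the inequality fails for every constant. The closest earlier result that I know is Viterbo's bound [V₃], with a non-sharp constant, for the displacement energy of a Lagrangian submanifold in terms of its volume.

Gromov's theorem [Gr] bounds from below the shadow of a symplectic ball on a complex line. For $1<k<n$ the shadow on $\mathbf C^k$ can have arbitrarily small volume [AM]. Its $k$-dimensional content, however, cannot be reduced at all.

**COROLLARY 4.3. (Non-Squeezing of Shadows).** *Suppose a ball of radius $R$ is symplectically embedded in $\mathbf C^n$, and the projection of its image to $\mathbf C^k$ is covered by open balls of radii $r_i$. Then $\sum r_i^k\ge R^k$.*

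We turn to boundaries. A hypersurface is *strictly $p$-convex* if its $p$ smallest principal curvatures have positive sum. The case $p=1$ is strict convexity, and $p=2n-1$ is strict mean convexity. A *closed characteristic* is a closed integral curve of $J\nu$, where $\nu$ is the outer normal.

Closed characteristics exist on compact hypersurfaces which are convex [We], star-shaped [R], or of contact type [V₁]. In general they need not exist, by examples of Ginzburg [Gi] and Herman [He]. A smooth example in $\mathbf R^4$ has recently been announced [X]. Our second main result locates the transition.

**THEOREM 7.1.** *For each $n\ge4$ there is a smooth, embedded, strictly $(n+1)$-convex sphere $S^{2n-1}\subset\mathbf R^{2n}$ with no closed characteristic.*

In particular, mean convexity does not force a periodic orbit. The number $n+1$ cannot be lowered, because of the following result. For $x\in\partial\Omega$ let
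$$h(x)=\min\left\{\tfrac1n\operatorname{tr}_\xi II\ :\ \xi\in\mathrm{LAG},\ \xi\subset T_x\partial\Omega\right\}.$$
The condition $h>0$ is strict Lagrangian convexity in the sense of [HL₁]. It follows from strict $n$-convexity, and it does not imply contact type.

**THEOREM 5.1.** *Suppose $\Omega\subset\mathbf C^n$ is a smoothly bounded domain with $h>0$. Then $\partial\Omega$ carries a closed characteristic $\gamma$, possibly multiply traversed, with*
$$\int_\gamma h\,ds\le2\pi\qquad\text{and}\qquad \operatorname{area}(\gamma)\ge c(\Omega).$$
*In particular, if $h\ge1/R$, then $c(\Omega)\le\pi R^2$.*

The construction for Theorem 7.1 does not reach $n=2,3$, and those cases are left open.

Several of the ideas used here have precedents. Bounding a period by an index is the Sturm argument of Ginzburg and Gürel [GG]. Curvature versions for magnetic flows appear in [BT] and [A], and the rotation of characteristics is related to the second fundamental form in [CE]. Applying a maximum principle at a Floer generator of prescribed index goes back to Thomas and Yau [TY]. The barriers in §4 are built from Huisken's kernel [Hu]. The plug in §7 uses Wilson's mirror principle [Wi], as in [Gi].

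**Conventions:**

1. The symplectic form is $\omega(v,w)=\langle Jv,w\rangle$, and Hamilton's equation is $\dot z=J\nabla H$. The area of a loop is the integral of $\omega$ over a spanning disk.
2. The trace of a quadratic form $A$ on a plane $\xi$ is written $\operatorname{tr}_\xi A$. The unit sphere has second fundamental form $II=I$.

## 2. Lagrangian Traces and the Mean Index.

Let $S(s)$ be a 1-periodic family of symmetric matrices, and let $\dot\Phi=JS\Phi$ with $\Phi(0)=I$. The *mean index* $\Delta$ is $1/\pi$ times the asymptotic growth rate of $\arg\det_{\mathbf C}$ of the unitary part of $\Phi(s)$. It depends continuously on $S$. If $1$ is not an eigenvalue of $\Phi(1)$, then the Conley–Zehnder index $\mu$ satisfies
$$|\mu-\Delta|\le n.\tag{2.1}$$
Here $\mu=n$ when $S$ is small and positive definite. See [SZ] and [GG, §2]. The indices of a 1-periodic orbit of $H$ are those of $S=\operatorname{Hess}H$ along it.

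**LEMMA 2.1.** *For every $\xi\in\mathrm{LAG}$,*
$$\pi\Delta=\lim_{\ell\to\infty}\frac1\ell\int_0^\ell\operatorname{tr}_{\Phi(s)\xi}S(s)\,ds.$$

**Proof.** Let $e_1,\dots,e_n$ be an orthonormal basis of $\xi$, and set $D(s)=\det_{\mathbf C}(\Phi e_1,\dots,\Phi e_n)$. An orthonormal basis $e'_j$ of $\Phi(s)\xi$ is a unitary basis of $\mathbf C^n$. Hence
$$\frac d{ds}\arg D=\sum_j\langle JSe_j',Je_j'\rangle=\operatorname{tr}_{\Phi(s)\xi}S.$$

Write $\Phi v=Av+B\bar v$ with complex matrices $A,B$. Then $AA^*-BB^*=I$, so $\|A^{-1}B\|<1$. Also $\det A$ has the same argument as the determinant of the unitary part of $\Phi$. If $E$ is the unitary matrix with columns $e_j$, then
$$D=\det A\cdot\det E\cdot\det(I+E^{-1}A^{-1}B\bar E).$$
The eigenvalues in the last factor stay in the right half-plane, so its argument is bounded. ∎

**COROLLARY 2.2.** *Let $z$ be a 1-periodic orbit of an autonomous Hamiltonian $H$. Suppose $q$ is a continuous function such that, along $z$,*
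$$q\le\operatorname{tr}_\xi\operatorname{Hess}H\quad\text{for all }\xi\in\mathrm{LAG}\text{ with }\xi\subset\ker dH.$$
*Then $\int_0^1q(z(s))\,ds\le\pi\Delta(z)$.*

**Proof.** Every hyperplane contains a Lagrangian plane, and the linearized flow preserves $\ker dH$. ∎

**Spectral Invariants.** Let $M=\mathbf C^n/\ell\mathbf Z^{2n}$. For $H\in C^\infty(S^1\times M)$, the action of a contractible loop $z$ is
$$\operatorname{area}(z)-\int_0^1H(s,z(s))\,ds.$$
Let $\sigma(H)$ be Schwarz's spectral invariant of the fundamental class [S]. We use the following known properties.

1) One has $\sigma(0)=0$, and $\sigma(H+a)=\sigma(H)-a$ for constants $a$. If $H\le K$, then $\sigma(H)\ge\sigma(K)$. In particular, $\sigma$ is Lipschitz for the uniform norm.

2) The number $\sigma(H)$ is the action of a contractible 1-periodic orbit. If $H$ is non-degenerate, this orbit can be chosen with $\mu=n$.

3) On a product of tori, $\sigma(H\oplus K)=\sigma(H)+\sigma(K)$ (see [EP]).

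By (2.1) and approximation, Property 2) implies:

2)′ For every $H$, the number $\sigma(H)$ is the action of a contractible 1-periodic orbit with $\Delta\le2n$.

If $H$ has compact support in $\mathbf C^n$, then $\sigma(H)$ is the same for all large $\ell$. Indeed, it varies continuously with $\ell$ inside a fixed action spectrum of measure zero. Following [V₂] and [S], the *spectral capacity* of an open set $U$ is
$$c(U)=\sup\{\sigma(F):F\in C^\infty_{\rm cpt}(S^1\times U)\}.$$
It lies between the Hofer–Zehnder capacity and the displacement energy [FGS, Theorem 1 and the remarks preceding it]. In particular, $c(U)\ge\pi R^2$ if $U$ contains a symplectic ball of radius $R$.

## 3. The Parabolic Comparison Theorem.

**PROPOSITION 3.1.** *Let $H_t$, $0\le t\le T$, be a smooth family of functions on $M$. Suppose that at each point*
$$\partial_tH_t\le\operatorname{tr}_\xi\operatorname{Hess}H_t\quad\text{for all }\xi\in\mathrm{LAG}\text{ with }\xi\subset\ker dH_t.$$
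*Then $\sigma(H_0)\le\sigma(H_T)+2\pi nT$.*

**Proof.** By Corollary 2.2, every 1-periodic orbit $z$ of $H_t$ with $\Delta\le2n$ satisfies $\int_0^1\partial_tH_t(z)\,ds\le2\pi n$. Fix $\epsilon>0$. By compactness and the continuity of $\Delta$, if $K\in C^\infty(S^1\times M)$ is sufficiently small, then
$$\int_0^1\partial_tH_t(z(s))\,ds\le2\pi n+\epsilon\tag{3.1}$$
for all $t$ and all 1-periodic orbits $z$ of $H_t+K$ with $\Delta\le 2n$.

We can choose an arbitrarily small $K$ so that $H_t+K$ is non-degenerate for almost every $t$. To see this, take finitely many $K_i$ such that, for all $t$, the image of each point under the time-one map of $H_t+\sum a_iK_i$ depends submersively on small $a$. Then apply the theorems of Sard and Fubini.

The function $\varphi(t)=\sigma(H_t+K)$ is Lipschitz. Suppose it is differentiable at $t$ and that $H_t+K$ is non-degenerate. Near $t$ the periodic orbits form finitely many smooth families. Along some sequence $t_j\to t$, the function $\varphi$ equals the action of one such family with $\mu=n$. Orbits are critical points of the action, so
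$$\varphi'(t)=-\int_0^1\partial_tH_t(z(s))\,ds$$
for an orbit $z$ in this family. By (2.1) and (3.1), $\varphi'(t)\ge-2\pi n-\epsilon$. Integrate, and let $K$ and $\epsilon$ tend to zero. ∎

**DEFINITION 3.2.** A smooth function $u(x,t)=u_t(x)$ on $\mathbf C^n\times[0,T]$ is *LAG-subcaloric* if
$$\partial_tu\le\operatorname{tr}_\xi\operatorname{Hess}u_t\qquad\text{for all }\xi\in\mathrm{LAG}.$$

The time-independent examples are the smooth LAG-plurisubharmonic functions. By the chain rule, if $u^1,\dots,u^k$ are LAG-subcaloric and $\Psi$ is smooth, convex and non-decreasing in each variable, then $\Psi(u^1,\dots,u^k)$ is LAG-subcaloric.

**THEOREM 3.3. (Comparison).** *If $u$ is LAG-subcaloric and $\{u\le0\}$ is compact, then*
$$c(\{u_0<0\})\ \le\ c(\{u_T<0\})+2\pi nT.$$

**Proof.** Let $F$ have compact support in $\{u_0<0\}$. Choose a smooth non-decreasing $\chi$, vanishing near $[0,\infty)$, with $\chi(u_0)\le F$. Set $H_t=\chi(u_t)$, regarded as a function on a large torus.

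Where $\chi'>0$, a plane $\xi\subset\ker dH_t$ lies in $\ker du_t$. Hence $\operatorname{tr}_\xi\operatorname{Hess}H_t=\chi'\operatorname{tr}_\xi\operatorname{Hess}u_t\ge\partial_tH_t$. Where $\chi'=0$, also $\chi''=0$, and both sides vanish. Proposition 3.1 now gives
$$\sigma(F)\le\sigma(H_0)\le\sigma(H_T)+2\pi nT,$$
and $H_T$ has compact support in $\{u_T<0\}$. ∎

## 4. The Covering Theorem.

**THEOREM 4.1.** *If an open set $U\subset\mathbf C^n$ is covered by countably many open balls $B(y_i,r_i)$, then $c(U)\le\pi(\sum r_i^n)^{2/n}$.*

The sharp constant comes from the following barrier.

**LEMMA 4.2.** *Suppose finitely many open balls $B(y_i,r_i)$ satisfy $\sum r_i^n<R^n$, and set $T=R^2/2n$. For each $a\in\mathbf C^n$ there is a LAG-subcaloric function $v$ on $\mathbf C^n\times[0,T]$ with*
$$v(\cdot,0)<0\ \text{ on each ball},\qquad\text{and}\qquad v(a,T)>0.$$

**Proof.** Translate so that $a=0$. The kernel $\rho=s^{-n/2}e^{-|x|^2/4s}$ satisfies
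$$\partial_s\rho-\operatorname{tr}_\xi\operatorname{Hess}\rho=\frac{|P_{\xi^\perp}x|^2}{4s^2}\,\rho\ \ge\ 0$$
for every $n$-plane $\xi$. Put
$$\theta_i=\frac{r_i^2}{R^2},\qquad s_i=\frac{\theta_iT}{1-\theta_i},\qquad z_i=\frac{y_i}{1-\theta_i},$$
so that $s_i/(s_i+T)=\theta_i$. Define
$$w(x,t)=\sum_i\Big(\frac{s_i}{s_i+t}\Big)^{n/2}\exp\Big\{\frac{|z_i|^2}{4(s_i+T)}-\frac{|x-z_i|^2}{4(s_i+t)}\Big\}.$$
Then $-w$ is LAG-subcaloric, and therefore so is $-\log w$. The function $|x|^2+2nt$ is also LAG-subcaloric. Set
$$v=-\log w+\frac{|x|^2+2nt}{4T}-\frac n2.$$
Since $w(0,T)=\sum\theta_i^{n/2}<1$, we have $v(0,T)>0$.

At $t=0$, completing the square shows that the $i$-th exponent in $w$ equals
$$\frac{|x|^2}{4T}-\frac{|x-y_i|^2}{4\theta_iT}.$$
Since $4\theta_iT=2r_i^2/n$, keeping only the $i$-th term gives
$$v(x,0)\le\frac n2\Big(\frac{|x-y_i|^2}{r_i^2}-1\Big).\qquad∎$$

**Proof of Theorem 4.1.** Suppose $\sum r_i^n<R^n$, and set $T=R^2/2n$. Let $F$ be supported in $S^1\times K$, with $K\subset U$ compact. Finitely many of the balls cover $K$.

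Choose $C$ so that $v^0=|x|^2+2nt-C$ is negative on $K\times\{0\}$. The set $\{v^0(\cdot,T)\le0\}$ is compact. By Lemma 4.2 there are LAG-subcaloric functions $v^1,\dots,v^k$, negative on $K\times\{0\}$, such that $\max_{0\le j\le k}v^j(\cdot,T)>0$ on all of $\mathbf C^n$. The function
$$u=\frac1\beta\log\sum_{j=0}^ke^{\beta v^j}\ \ge\ \max_j v^j$$
is LAG-subcaloric. It is negative on $K\times\{0\}$ when $\beta$ is large. Moreover $\{u\le0\}$ is compact and $\{u_T<0\}$ is empty. Theorem 3.3 gives $\sigma(F)\le2\pi nT=\pi R^2$. ∎

**COROLLARY 4.3.** *Let $P:\mathbf C^n\to\mathbf C^k$ be the projection. If $U$ is open and $P(U)$ is covered by open balls of radii $r_i$, then $c(U)\le\pi(\sum r_i^k)^{2/k}$. In particular, $\sum r_i^k\ge R^k$ if $U$ is a symplectic ball of radius $R$.*

**Proof.** Given $F$ with compact support in $U$, choose $H\in C^\infty_{\rm cpt}(P(U))$ with $H\circ P\le F$. Properties 1) and 3) give $\sigma(F)\le\sigma(H\oplus0)=\sigma(H)$. Now apply Theorem 4.1 in $\mathbf C^k$. ∎

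**REMARK 4.4. (The Exponent in Theorem 4.1).** Every neighborhood $U$ of the torus $\{|z_1|=\dots=|z_n|=1\}$ has $c(U)\ge\pi$.

To see this, fix $0<a<\pi$. Take a radial function $g\le0$ on $\mathbf C$, supported in a thin annulus about the unit circle, whose only critical values are $0$ and $-a$. Its non-constant orbits have action outside $[0,a]$, while $0<\sigma(g)\le a$. Hence $\sigma(g)=a$.

By Property 3), the function $G=\sum g(z_j)+(n-1)a$ has $\sigma(G)=a$. It is non-negative outside the product of the annuli, so some $F\le G$ has compact support in $U$. This proves the claim.

For $s>n$ the torus has covers with $\sum r_i^s$ arbitrarily small. Thus the exponent $n$ cannot be raised.

## 5. Lagrangian Convex Boundaries.

**THEOREM 5.1.** *Suppose $\Omega\subset\subset\mathbf C^n$ has smooth boundary with $h>0$. Then $\partial\Omega$ carries a closed characteristic $\gamma$, possibly multiply traversed, with $\int_\gamma h\,ds\le2\pi$ and $\operatorname{area}(\gamma)\ge c(\Omega)$. If $h\ge1/R$, then $c(\Omega)\le\pi R^2$.*

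**Proof.** By [HL₁, Theorem 12.4], $\Omega$ has a defining function $\rho$ which is strictly LAG-plurisubharmonic near $\overline\Omega$. Say $\operatorname{tr}_\xi\operatorname{Hess}\rho\ge a>0$ on $\overline\Omega$. Extend $h$ to a neighborhood of $\partial\Omega$ by using the level sets of $\rho$.

Let $F$ have compact support in $\Omega$, with $\sigma(F)>0$. Take $\chi$ vanishing near $0$, with $0\le\chi'\le\lambda$ everywhere and $\chi'=\lambda$ on $(-\infty,-\delta]$. Set $H=\chi(\rho)$ on $\Omega$ and $H=0$ elsewhere. Fix $\lambda>2\pi n/a$ so large that $H\le F$ for all small $\delta$.

By 2)′, $H$ has an orbit $z$ with $\Delta\le2n$ and action at least $\sigma(F)$. By Corollary 2.2, this orbit does not lie in $\{\rho<-\delta\}$. Hence $|H|\le\lambda\delta$ along it, and
$$\operatorname{area}(z)\ge\sigma(F)-\lambda\delta.$$
For small $\delta$ the orbit is therefore non-constant. It traverses a closed characteristic on a level set of $\rho$ close to $\partial\Omega$. Corollary 2.2, with $q=nh|\nabla H|$, gives $\int_zh\,ds\le2\pi$, where $ds$ is arclength.

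Let $\sigma(F)\to c(\Omega)$, choosing $\delta$ each time so that $\lambda\delta\to0$. The lengths of the orbits are bounded above, and their areas are bounded below. The Arzelà–Ascoli theorem gives $\gamma$.

If $h\ge1/R$, then $\gamma$ has length at most $2\pi R$. The isoperimetric inequality gives $\operatorname{area}(\gamma)\le\pi R^2$. ∎

**EXAMPLE 5.2.** Let $n\ge3$, and let $\Omega$ be the tube of radius $\epsilon<1/3$ about the unit sphere in $\mathbf C\times\mathbf R\subset\mathbf C^n$. Its boundary is simply connected and strictly $3$-convex. The circles $|z_1|=1\pm\epsilon$ in the first axis are closed characteristics. When oriented by $J\nu$ they have areas of opposite signs. Thus $\partial\Omega$ satisfies the hypothesis of Theorem 5.1 but is not of contact type.

## 6. $(n+1)$-Convex Boundaries – The Local Model.

From now on $m=n-1\ge3$. Write points of $\mathbf C\times\mathbf C^m$ as $(\zeta,z)$, where $\zeta=\tau+it$ and $z=y+ix$. For a positive integer $N$ set
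$$\omega_N=d\tau\wedge dt+N\,dy\wedge dx,$$
so that $\omega_1=\omega$. Hamilton's equations for $\omega_N$ are
$$\dot t=H_\tau,\qquad\dot\tau=-H_t,\qquad\dot x=H_y/N,\qquad\dot y=-H_x/N.\tag{6.1}$$

We first reduce $(n+1)$-convexity to a condition involving no $x$-derivatives.

**DEFINITION 6.1.** A function $H$ is *admissible* at a point if $H_{yy}>0$ and
$$\mathcal S(H)\equiv\operatorname{tr}\big(H_{\zeta\zeta}-H_{\zeta y}H_{yy}^{-1}H_{y\zeta}\big)>0.$$
The subscripts denote blocks of the real hessian.

**LEMMA 6.2.** *Suppose $H$ is admissible on a compact set. For small $\kappa>0$, at the corresponding points, the hessian of $H(\zeta,y/\kappa,\kappa x)$ has positive trace on every $(n+1)$-plane.*

**Proof.** Complete the square in $y$. The new hessian has the form
$$\kappa^{-2}H_{yy}\big[y+\kappa L(\zeta,\kappa x)\big]+A[\zeta,\kappa x].$$
Here $L$ is linear, and $A$ is a quadratic form whose $\zeta$-block has trace $\mathcal S(H)$.

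The substitution $y\mapsto y+\kappa L$ differs from the identity by $O(\kappa)$. By the min-max principle it multiplies each ordered eigenvalue by $1+O(\kappa)$. So $m$ eigenvalues tend to $+\infty$, and the sum of the other $m+2=n+1$ tends to $\mathcal S(H)$. ∎

**DEFINITION 6.3.** Let $V\subset\mathbf C^m$ be a Lagrangian subspace. A *trap for $V$* consists of a non-empty compact set $\Lambda$ and smooth functions $f$ and $\theta$ near $\Lambda$, with values in $\mathbf R$ and $\mathbf R/2\pi\mathbf Z$ respectively, such that:

a) The set $\Lambda$ lies in a Lagrangian subspace transverse to $V$, and $f=0$ on $\Lambda$.

b) The Hamiltonian flow of $f$ preserves $\Lambda$, has no periodic orbit there, and satisfies $\dot\theta=1$ there.

c) At each point of $\Lambda$, $\operatorname{Hess}f$ is positive definite on $V\cap\ker df$.

Traps are constructed in Appendix A. Fix a trap for $V=\{x=0\}$. Fix also a smooth function $d\ge0$ on $\mathbf C^m$, with zero set $\Lambda$ and equal to $1$ outside a compact set. Put
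$$Z=\{0\}\times\Lambda,\qquad g=\tau\,(\tau^2+t^2+d(z)).$$

**PROPOSITION 6.4.** *For every small $\epsilon>0$ there are a smooth function $H$ on $\mathbf C^n$, a constant $C$, and diffeomorphisms $\Phi_N$ with the following properties.*

1) *$H=\epsilon\tau+t^2+|z|^2-C$ for $(t,z)$ outside a compact set, and $H_\tau=\epsilon$ for large $|\tau|$.*

2) *$H_\tau>0$ off $Z$.*

3) *Near $Z$, $H$ is the product of $f+\epsilon g$ with a smooth positive function.*

4) *$\Phi_N$ preserves $\omega_N$ and is the identity on $\{|\zeta|\ge1\}$.*

5) *Let $E$ be smooth and $\mathcal K$ compact. For $|\lambda|$ small, independently of $N$, the function $(H+\lambda E)\circ\Phi_N$ is admissible at each of its zeros in $\Phi_N^{-1}(\mathcal K)$.*

**Proof. Step 1. (A convex extension).** By a), $\Lambda$ lies in the graph $y=Lx$ of a linear map. We may therefore take $\theta$ to be a function of $x$ alone. By c), $F_0=f+Kf^2$ has $(F_0)_{yy}>0$ near $\Lambda$ when $K$ is large. Choose $\varrho>0$ and a small neighborhood $O$ of the $x$-projection of $\Lambda$, so that this holds for $x\in\overline O$ and $|y-Lx|\le3\varrho$.

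For $x\in O$, let $F_1$ be a regularized maximum of the three functions
$$F_0,\qquad M\big(\sqrt{\varrho^2+|y-Lx|^2}-2\varrho\big),\qquad F_\infty\equiv|z|^2-C.$$
We omit $F_0$ where $|y-Lx|>2\varrho$. For large $M$ and $C$, the function $F_1$ is smooth, equals $F_0$ near $\Lambda$, and equals $F_\infty$ for large $|y|$.

Let $\gamma(x)$ be a cutoff supported in $O$ and equal to $1$ near the projection of $\Lambda$. Then $F=\gamma F_1+(1-\gamma)F_\infty$ satisfies
$$F_{yy}>0,\qquad F=f+Kf^2\ \text{ near }\Lambda,\qquad F=F_\infty\ \text{ outside a compact set}.$$

Let $\psi$ be a cutoff equal to $1$ on $[-1,1]$, and set
$$H^0=t^2+F_\infty+\psi(t/\ell)(F-F_\infty).$$
For large $\ell$ we have $H^0_{yy}>0$ and $\mathcal S(H^0)\ge1$ everywhere. Fix $R_0$ so that $F=F_\infty\ge3$ and $d=1$ on $\{|z|\ge R_0\}$.

**Step 2. (An oscillating change of coordinates).** Let $\gamma_1(\zeta)$ be a cutoff supported in the unit disk and equal to $1$ near $0$. Let $\Phi_N$ be the time-$\eta$ flow, for $\omega_N$, of
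$$k=\tfrac12\gamma(x)\gamma_1(\zeta)\operatorname{Re}\big(e^{iN\theta(x)}\zeta^2\big).$$
This flow fixes $x$. For each $x$ it has the form
$$(\zeta,y)\mapsto(\phi(\zeta),\,y+b(\zeta)).$$
The factor $1/N$ in (6.1) cancels the factor $N$ in $k_x$. Hence $\phi-\mathrm{id}$ and $b$ are $O(\eta)$ in $C^2$ as functions of $\zeta$, uniformly in $x$ and $N$. Fix $\eta>0$ so small that, for all $N$,
$$\mathcal S(H^0\circ\Phi_N)\ge\tfrac12\qquad\text{on }\ \Phi_N^{-1}\{|z|\le R_0\}.\tag{6.2}$$

Near $Z$ the cutoffs equal $1$. Writing $e^{iN\theta/2}\zeta=\alpha_1+i\alpha_2$, the flow there is
$$\dot\alpha_1=\alpha_2,\qquad\dot\alpha_2=\alpha_1,\qquad\dot y=\alpha_1\alpha_2\nabla\theta.$$
Thus $\phi$ is linear, and $b=Q(\zeta)\nabla\theta$, where
$$Q=\int_0^\eta\big(\alpha_1\alpha_2\cosh2s+\tfrac12|\zeta|^2\sinh2s\big)ds,\qquad \operatorname{tr}Q_{\zeta\zeta}=\cosh2\eta-1>0.\tag{6.3}$$

By b), $F_y\cdot\nabla\theta=1$ on $\Lambda$. Fix a small neighborhood $U$ of $Z$ on which $H^0=t^2+F$ and $F_y\cdot\nabla\theta\ge\frac12$, and such that the formulas above hold on $\Phi_N^{-1}(U)$ for all $N$.

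**Step 3. (Flattening).** Choose a smooth convex function $\varsigma$ which vanishes near $0$ and equals $t^2$ for $|t|\ge1$. Set $\psi_r(t)=t^2-r^2\varsigma(t/r)$. This function equals $t^2$ near $0$ and is supported in $[-r,r]$. It is $O(r)$ in $C^1$. Its second derivative is at most $2$ and is bounded independently of $r$.

Let $\beta(\tau,z)$ be a cutoff equal to $1$ near $\{\tau=0,\ z\in\Lambda\}$, such that $\beta\psi_r$ is supported in $U$ for small $r$. Let $\beta_1$ be a cutoff supported in $U$ and equal to $1$ near $Z$. Choose a smooth non-decreasing function $a$ with $a(s)=s$ near $0$ and $a(s)=1$ for $s\ge1$. Define
$$G_0=\tau\,a(\tau^2+t^2+d),\qquad G=G_0-K\epsilon\beta_1G_0^2,\qquad H=H^0-\beta\psi_r+\epsilon G.$$

Properties 1) and 4) are clear. Property 3) holds because near $Z$
$$H=f+Kf^2+\epsilon g-K\epsilon^2g^2=(f+\epsilon g)\big(1+K(f-\epsilon g)\big).$$

For 2), note that $(G_0)_\tau>0$ off $Z$, so the same is true of $G_\tau$ for small $\epsilon$. Now
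$$H_\tau=\epsilon G_\tau-\beta_\tau\psi_r,$$
and $G_\tau$ has a positive lower bound where $\beta_\tau\ne0$. Hence 2) holds if $r$ is small compared with $\epsilon$.

**Step 4. (Admissibility).** Consider a zero of $H\circ\Phi_N$, and its image under $\Phi_N$. There are three cases.

If the image has $|z|\ge R_0$, then it has $|\zeta|>1$. There $\Phi_N$ is the identity and $H=\epsilon\tau+t^2+|z|^2-C$, which is admissible.

If the image has $|z|\le R_0$ and lies outside $U$, then (6.2) gives $\mathcal S\ge\frac12-O(\epsilon)$.

Suppose the image lies in $U$. Up to an error $O(\epsilon+r)$, the derivatives of $H$ of orders one and two are those of $t^2+F$, except that $H_{tt}=2-\beta\psi_r''\ge0$. The Schur complement of the $y$-block in the hessian of $F(x,y+b(\zeta))$ is $F_y\cdot b_{\zeta\zeta}$. Since $\phi$ is linear, (6.3) gives
$$\mathcal S(H\circ\Phi_N)=(2-\beta\psi_r'')\,|\nabla(t\circ\phi)|^2+(F_y\cdot\nabla\theta)(\cosh2\eta-1)+O(\epsilon+r).$$
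This is at least $\frac14(\cosh2\eta-1)$ for small $\epsilon$ and $r$.

In all three cases the $y$-block is uniformly positive. The bounds are independent of $N$, and they survive a perturbation of $H$ which is $C^2$-small on $\mathcal K$. This proves 5). ∎

## 7. $(n+1)$-Convex Boundaries – The Aperiodic Sphere.

**THEOREM 7.1.** *For each $n\ge4$ there is a smooth, embedded, strictly $(n+1)$-convex sphere $S^{2n-1}\subset\mathbf C^n$ with no closed characteristic.*

We shall place two mirror copies of the local model at the poles $(\pm1,0)$ of the unit sphere $S$. Near the Hopf circle $z=0$ we use the symplectic coordinates
$$s=\arg\zeta,\qquad I=\tfrac12(|\zeta|^2+|z|^2-1),\qquad w=e^{-is}z.$$
Here $S=\{I=0\}$, and its characteristics are the curves $w=\text{const}$. Fix the box
$$\mathcal B=\{-\pi/4\le s\le3\pi/2,\ |w|\le1/2\}\subset S.$$

Suppose we replace $I=0$ by $I=-k(s,w)$, with $k$ compactly supported in the interior of $\mathcal B$. This composes the holonomy of the characteristics with the Hamiltonian diffeomorphism generated by $k$. We call this *inserting* the diffeomorphism. If $k$ is $C^2$-small, the hypersurface remains strictly convex.

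We also use two standard consequences of the theory of generating functions.

- A symplectic map which is $C^\infty$-close to the identity on a ball agrees on a smaller ball with a compactly supported one, also close to the identity.
- A symplectic map supported in a fixed ball and $C^\infty$-close to the identity is generated by a $C^\infty$-small, compactly supported Hamiltonian.

**Proof of Theorem 7.1. Step 1. (Transverse planes at the poles).** Between $s=0$ and $s=\pi$, insert a small diffeomorphism equal to $w\mapsto e^{i\alpha}w$ near $0$, with $\alpha>0$ small. Insert its inverse after $s=\pi$. In the coordinate $z$, the holonomy from one pole to the other is now $A=-e^{i\alpha}$ near $0$.

The planes $V=\{x=0\}$ and $A^{-1}V$ are transverse. By Proposition A.1 there is a trap $(\Lambda,f,\theta)$ for $V$ such that
$$(A\Lambda,\ -f\circ A^{-1},\ -\theta\circ A^{-1})$$
is also a trap for $V$. Apply Proposition 6.4 to both traps, using $d$ and $d\circ A^{-1}$ respectively, and the same $\epsilon$. Call the results $H^\pm$, $C^\pm$, $\Phi_N^\pm$. These data are now fixed, and only $N$ remains to be chosen.

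**Step 2. (Gluing in the models).** Put $\delta=2/(\epsilon N)$. Near the pole $(\pm1,0)$ introduce primed coordinates by
$$\pm\zeta=1+\tfrac12\delta^2(\epsilon\tau'-C^\pm)+i\delta t',\qquad z=\delta z'.\tag{7.1}$$
In these coordinates $\omega$ is a constant multiple of $\omega_N$, and $S$ is given by
$$\epsilon\tau'+t'^2+|z'|^2-C^\pm+\tfrac14\delta^2(\epsilon\tau'-C^\pm)^2=0.$$

On a large fixed box in the primed coordinates, replace this hypersurface by
$$H^\pm+\delta^2E^\pm=0.$$
Here $E^\pm$ vanishes near $Z^\pm$ and equals $\frac14(\epsilon\tau'-C^\pm)^2$ outside a small neighborhood of $Z^\pm$. By 1) of Proposition 6.4, the new piece fits smoothly with $S$.

For large $N$ the new defining function has positive $\tau'$-derivative off $Z^\pm$. On $Z^\pm$ its differential is non-zero, since $df\ne0$. So the new piece is a smooth hypersurface, and it is a continuous graph over $(t',z')$. Adding a small cut-off multiple of $\tau'$ to the defining function isotopes it to a smooth graph. Hence the result is still a sphere.

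**Step 3. (Trapping).** We drop the primes in this step and the next. At the second pole we use $A^{-1}z$ as coordinate. By 3) of Proposition 6.4, there are $t_0>0$ and a neighborhood $W$ of $\Lambda$, independent of $N$, such that over $\{|t|\le t_0\}\times W$ the two pieces are
$$f+\epsilon g=0\qquad\text{and}\qquad-f+\epsilon g=0.\tag{7.2}$$

Off $Z^\pm$, the function $t$ increases strictly along characteristics. The sets $Z^\pm$ are invariant, and they carry the flows of $\pm f$ on $\Lambda$, up to a time change. Hence the modified box $\mathcal B$ contains no closed characteristic.

In the first piece the set $\{\tau=0,\ z\in\Lambda\}$ is invariant under the flow of $f+\epsilon g$, and on it $\dot t=\epsilon t^2$. The characteristics through $\{t=-t_0,\ \tau=0,\ z\in\Lambda\}$ therefore never reach $t=0$. So infinitely many characteristics enter $\mathcal B$ and never leave it.

**Step 4. (Matching entrances and exits).** Let $P_\pm$ be the holonomy from $t=-t_0$ to $t=t_0$ in the two pieces, where it is defined. The map $\zeta\mapsto-\zeta$ preserves $\omega_N$, interchanges the hypersurfaces (7.2), and reverses $t$. Hence $P_-P_+$ fixes each point whose characteristic crosses the first piece while staying over $W$.

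Choose neighborhoods $\Lambda\subset W_1\subset\subset W_2\subset\subset W_3\subset\subset W$. Outside $W_1$, equations (6.1) show that $dz/dt$ is $O(1/N)$ in $C^\infty_{\rm loc}$. Thus for large $N$ a characteristic starting in $W_3$ stays over $W$. One starting outside $W_2$ avoids $W_1$.

Consequently $P_-P_+$ is the identity on the part of $W_3$ where $P_+$ is defined. Outside $W_2$ it is defined everywhere and is close to the identity. It therefore extends to a smooth symplectic map, which tends to the identity in $C^\infty_{\rm loc}$ as $N\to\infty$.

The holonomy from $\{t=t_0\}$ at the first pole to $\{t=-t_0\}$ at the second also tends to the identity in $C^\infty_{\rm loc}$. Insert a correction between the poles which makes it exactly the identity on a ball containing $W$.

Now write the holonomy across the whole of $\mathcal B$ in the coordinate $w/\delta$. It extends to a symplectic map supported in a fixed ball, and this map tends to the identity in $C^\infty$. Insert its inverse near the exit of $\mathcal B$.

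Both corrections have Hamiltonians of the form $\delta^2k_N(s,w/\delta)$, where $k_N$ has fixed compact support and $k_N\to0$ in $C^\infty$. For large $N$ they preserve strict convexity. Fix such an $N$, large enough also for 5) of Proposition 6.4 to apply with $\lambda=\delta^2$.

The modified box is now a plug: *every characteristic which enters it is either trapped, or leaves with the same value of $w$.*

**Step 5. (Removing the closed characteristics).** Choose $n$ distinct trapped entrance points $w_1,\dots,w_n$. Their Hopf circles are $n$ distinct points of $\mathbf P^{n-1}(\mathbf C)$. Some Hamiltonian diffeomorphism of $\mathbf P^{n-1}(\mathbf C)$ carries the coordinate points to these points. Lift it to a symplectomorphism $\Psi$ of $\mathbf C^n\setminus\{0\}$ which preserves the norm and commutes with scalar multiplication.

Take an ellipsoid $\sum a_j|z_j|^2=1$ in $\mathbf C^n$, with the $a_j$ rationally independent and close to $1$. Its image under $\Psi$ is $C^\infty$-close to $S$ and has exactly $n$ closed characteristics. Near $\mathcal B$ the image is a graph $I=k(w)$ with $k$ small. The closed characteristics lie over critical points of $k$ close to the $w_j$.

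The time-one flow of $s\,k(w)$ takes this graph to $I=0$, and it fixes the $w$-coordinates of those critical points. A small Hamiltonian diffeomorphism in $w$ then moves them to the $w_j$. Cut off both Hamiltonians outside a neighborhood of $\mathcal B$. We obtain a strictly convex sphere $S'$ which agrees with $S$ near $\mathcal B$, and each of whose closed characteristics enters $\mathcal B$ at some $w_j$.

Let $\Sigma$ be $S'$ with $\mathcal B$ replaced by the plug. A closed characteristic of $\Sigma$ cannot lie inside the plug, so it crosses the plug each time that it enters. It would therefore determine a closed characteristic of $S'$ avoiding all the $w_j$. Hence $\Sigma$ has none.

**Step 6. (Convexity).** By (7.1), the maps $(\Phi_N^\pm)^{-1}$ define symplectomorphisms of $\mathbf C^n$ with disjoint supports. These supports meet $\Sigma$ only in the pieces glued in at Step 2. Apply both maps.

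Next apply the symplectic map $(\tau,t)\mapsto(\sqrt N\tau,\ t/\sqrt N)$. Since $\epsilon\delta/2=1/N$, the coordinates $\zeta'$ and $z'$ now differ from the ambient coordinates $\zeta$ and $z$ by separate homotheties and a translation. Such changes preserve admissibility.

By 5) of Proposition 6.4, the resulting sphere has admissible defining functions on two compact pieces, and it is strictly convex elsewhere. Finally apply the symplectic map $(y,x)\mapsto(\kappa y,x/\kappa)$ with $\kappa$ small. The two pieces become strictly $(n+1)$-convex by Lemma 6.2, and the rest stays strictly convex. All these maps carry characteristics to characteristics, so the proof is complete. ∎

**COROLLARY 7.2.** *Let $n\ge4$ and $1\le p\le2n-1$. Every compact, embedded, strictly $p$-convex hypersurface in $\mathbf R^{2n}$ has a closed characteristic if and only if $p\le n$.*

**Proof.** Strict $p$-convexity implies strict $(p+1)$-convexity. Combine Theorems 5.1 and 7.1. ∎

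## Appendix A. The Existence of Traps.

**PROPOSITION A.1.** *Let $m\ge3$, and let $V_+,V_-\subset\mathbf C^m$ be transverse Lagrangian subspaces. There is a trap $(\Lambda,f,\theta)$ for $V_+$ such that $(\Lambda,-f,-\theta)$ is a trap for $V_-$.*

**Proof.** We first suspend part of a baker's transformation. Let $X\subset\{0,1\}^{\mathbf Z}$ be a non-empty, closed, shift-invariant set without periodic points, for example a Sturmian shift. Take non-zero smooth functions $\beta_1,\beta_2\ge0$ with compact support in $(\pi,2\pi)$ and $(0,\pi)$ respectively. For $a\in X$, let $v_a(\theta)$ and $w_a(\theta)$ be the bounded solutions on $\mathbf R$ of
$$v'=v+\sum_ka_k\beta_1(\theta-2\pi k),\qquad w'=-w+\sum_ka_k\beta_2(\theta-2\pi k).$$

For $0\le\theta\le\pi$, the number $v_a(\theta)$ is a fixed non-zero multiple of $e^\theta\sum_{k\ge0}a_ke^{-2\pi k}$. It determines $a_k$ for $k\ge0$, and $w_a(\theta)$ then determines the other entries. For $\pi\le\theta\le2\pi$, the number $w_a(\theta)$ determines $a_k$ for $k\le0$, and $v_a(\theta)$ then determines the rest.

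Thus the curves $(\theta,v_a,w_a)$ fill out a compact set $\Lambda\subset S^1\times\mathbf R^2$, homeomorphic to the suspension of $X$.

On the compact part of $\Lambda$ where $\theta\in\operatorname{supp}\beta_1\cup\operatorname{supp}\beta_2$, the symbol $a_0$ is continuous. Extend it to a smooth function which is locally constant near that part, and set $b_i=a_0\beta_i(\theta)$. Near $\Lambda$ the functions $b_i$ have zero derivatives in $v$ and $w$.

For large $R$, use coordinates on an open subset of $\mathbf R^m$ given by $q_1+iq_2=(R+v)e^{i\theta}$ and $q_3=w$. Place $\Lambda$ in $\{q_4=\dots=q_m=0\}$, and set
$$Y=\partial_\theta+(v+b_1)\partial_v+(-w+b_2)\partial_w-\sum_{j\ge4}q_j\partial_{q_j}.$$
The flow of $Y$ preserves $\Lambda$, has $\dot\theta=1$, and has no periodic orbit on $\Lambda$.

On $T^*\mathbf R^m$, with fiber coordinate $\eta$, let $f=\eta\cdot Y(q)$. Regard $\Lambda$ as a subset of the zero section, where the Hamiltonian flow of $f$ is the flow of $Y$. Let $B=\operatorname{diag}(1,1,-1,\dots,-1)$. The linear symplectic group is transitive on transverse pairs of Lagrangian subspaces, so we may assume that
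$$V_\pm=\{q=\pm B\eta\}.$$
Both are transverse to the zero section. This gives a) and b) of Definition 6.3 for both traps.

It remains to check c). At a point of $\Lambda$, on the vector $(\pm B\eta,\eta)\in V_\pm$, we have
$$df=\eta\cdot Y,\qquad \pm\operatorname{Hess}f=2\,\eta\cdot(DY)B\eta.$$
The field $\partial_\theta$ is an infinitesimal rotation of the $(q_1,q_2)$-plane, so it contributes nothing to the second expression. Let $\eta_v,\eta_\theta$ be the components of $\eta$ along the unit radial and angular vectors. Since $|d\theta|=O(1/R)$,
$$\eta\cdot(DY)B\eta=\eta_v^2+\sum_{j\ge3}\eta_j^2+O(|\eta|^2/R).$$
The angular component of $Y$ is $R+v$, and its other components are bounded. Hence $\eta\cdot Y=0$ forces $\eta_\theta=O(|\eta|/R)$. For large $R$ the quadratic form is therefore positive definite on $\{\eta\cdot Y=0\}$. ∎
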